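\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Unif}{Unif}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf Dimension-Free Removal of Truncation for the Multivariate Normal Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Methods designed for normal data lose their guarantees when observations are recorded only if they fall in a given set. The usual remedy is to redesign each method around the truncated likelihood. We show that the truncation can instead be removed from the data. Suppose that a normal distribution with unknown mean and unknown covariance is truncated to an arbitrary measurable set of probability at least $\alpha$, and that membership in the set can be queried. We give an algorithm that produces a draw within total variation distance $\varepsilon$ of the untruncated distribution from a number of observations and queries that is polynomial in $1/\alpha$ and $\log(1/\varepsilon)$ and does not depend on the dimension $d$. Sampling from a fitted distribution, in comparison, takes about $d^2/\varepsilon^2$ observations. It follows that every estimator or test for normal data can be run on truncated data, with a sample size that is larger by a factor polynomial in $1/\alpha$ and polylogarithmic in the original size. In particular, a sample size linear in $d$ suffices to estimate the mean in Mahalanobis distance and the covariance in spectral norm, and guarantees of robustness and privacy carry over.
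\end{abstract}

\section{Introduction}

\subsection{Inference from Truncated Samples}

Consider a normal population $P=N(\mu,\Sigma)$ on $\R^d$, where the mean $\mu$ and the positive definite covariance matrix $\Sigma$ are unknown. A draw $y$ from $P$ is recorded with probability $w(y)$ and is otherwise lost without trace. The observations are then independent draws from
\begin{equation}\label{model}
P_w(dy)=\frac{w(y)}{a}\,P(dy),\qquad a=\int w\,dP .
\end{equation}
The main case is truncation to a set $S$, for which $w=I_S$, but any measurable $w:\R^d\to[0,1]$ is allowed. We assume that a lower bound $\alpha\le a$, $\alpha>0$, is known. We access $w$ only through an oracle, which accepts a queried point $y$ with probability $w(y)$, independently of everything else. For $w=I_S$ this is a membership test. One dimension is enough to see why the problem is not a matter of reweighting.

\begin{example}\label{ex:window}
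Let $Y\sim N(0,\sigma^2)$ be recorded only if $|Y|\le c$, where $c$ is much smaller than $\sigma$. The observations are nearly uniform on $[-c,c]$, whereas most of the population lies outside this interval. No weighting or thinning of the observations resembles a sample from $P$. All that can be learned about the population must be extrapolated from the slight curvature of the density inside the interval.
\end{example}

Truncated normal samples were studied as early as \citet{Galton}. For an arbitrary set $S$ in high dimension, \citet{DGTZ} gave the first polynomial-time estimator. They maximize the truncated likelihood by stochastic gradient steps and, for fixed $\alpha$, learn $P$ to total variation distance $\varepsilon$ from $\tilde O(d^2/\varepsilon^2)$ observations. They also show that estimation under an arbitrary set is impossible without the oracle. \citet{KKT} make the running time and the number of queries polynomial in $1/\alpha$. Unknown sets from restricted classes are treated by \citet{KTZ}, \citet{LMZ} and \citet{LSSW}.

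Many questions about a normal population can be answered with far fewer than $d^2$ untruncated observations. Under truncation such questions have been taken up one at a time. For example, \citet{BDNP} reduce the sample size to about the number of nonzero entries of $\Sigma^{-1}$, and \citet{CGWY} test for a zero mean with $O(\sqrt d)$ observations when $\Sigma=I$. This leaves the question of whether every such problem is about as easy with truncation as without it.

\subsection{Correcting the Sample}

One way to answer the question for all problems at once is to turn observations from $P_w$ into draws from $P$. \citet{CGR} call a procedure of this kind a sampling corrector, and ask when correcting a distribution is cheaper than learning it. The closest earlier result is due to \citet{FKT}. They generate exact draws from a Boolean product distribution at an expected cost of $O(\log d)$ truncated observations each. Their method assembles a draw one coordinate at a time. It needs independent coordinates, and a set $S$ in which each coordinate can be flipped with constant probability.

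For the normal model \eqref{model}, the only corrector we know of estimates $(\mu,\Sigma)$ and samples from the fit. By the bound above, it uses $\tilde O(d^2/\varepsilon^2)$ observations for one draw of accuracy $\varepsilon$, and $\tilde O(Nd^2)$ observations for $N$ draws of constant joint accuracy. For fixed $\alpha$, we reduce these sample sizes to
$$
O\big(\log^3(1/\varepsilon)\big)\qquad\text{and}\qquad O\big(N\log^2N\big),
$$
respectively. The constants are polynomial in $1/\alpha$ and do not depend on $d$, $\mu$, $\Sigma$ or $w$.

\subsection{Outline}

Our sampler never estimates a parameter. It forms linear combinations of observations, and it uses the oracle to decide which combinations to keep. Let $\cO_M$ be the group of orthogonal $M\times M$ matrices $O$ with $O\one=\one$, where $\one$ is the vector of ones. For a list $X=(x_1,\dots,x_M)$ of points in $\R^d$, write $OX$ for the list with entries $\sum_jO_{ij}x_j$. The following classical fact, which underlies rotation tests \citep{Langsrud}, provides moves that preserve $P$ and require no knowledge of it.

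\begin{lemma}\label{lem:inv}
If $X\sim P^{M}$ and $O\in\cO_M$, then $OX\sim P^{M}$.
\end{lemma}
\begin{proof}
The list $OX$ is jointly normal with mean $(O\one)\otimes\mu=\one\otimes\mu$ and covariance $(OO^T)\otimes\Sigma=I\otimes\Sigma$.
\end{proof}

Section~\ref{sec:sampler} builds the sampler from these moves and states the main theorem. Section~\ref{sec:est} applies it to estimation. In Section~\ref{sec:theory} we give the two inequalities that explain its convergence, together with lower bounds. Section~\ref{sec:concl} concludes. The remaining proofs are in Appendix~\ref{app:proofs}, and pseudo-code is in Appendix~\ref{app:alg}.

\section{Sampling from the Untruncated Distribution}\label{sec:sampler}

We first describe a Markov step that leaves $P$ invariant and consumes two observations from $P_w$ (Section~\ref{sub:exchange}). We then combine it with random rotations to obtain the sampler (Section~\ref{sub:alg}).

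\subsection{The Exchange Step}\label{sub:exchange}

Let $O_\theta=\exp(\theta\Omega)\in\cO_3$ be the rotation by angle $\theta$ about $\one$, where
$$
\Omega=\frac1{\sqrt3}\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix}.
$$
The diagonal entries of $O_\theta$ equal $\rho(\theta)=(1+2\cos\theta)/3$. For a triple of points $(x,z_1,z_2)$ we write
$$
(x_\theta,z_{1,\theta},z_{2,\theta})=O_\theta(x,z_1,z_2),\qquad W_\theta=w(z_{1,\theta})\,w(z_{2,\theta}).
$$

Fix a step size $\delta>0$. Given the current point $x$, the \emph{exchange step} takes two fresh observations $z_1,z_2$ and sets $\theta=s-t$ for independent $s,t\sim\Unif(0,\delta)$. It queries the oracle at $z_{1,\theta}$ and $z_{2,\theta}$. If both are accepted, it moves to $x_\theta$, and otherwise it stays at $x$. The point $x$ is free to leave $S$. We require only that its two partners could still have been observed after the rotation.

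The step borrows from several sources. Auxiliary draws that cancel an unknown factor in an acceptance ratio appear in \citet{Moller} and in the exchange algorithm of \citet{MGM}. Rotating against a normal vector is the move of elliptical slice sampling \citep{MAM}. In those methods the auxiliary variables are simulated from a specified distribution, while here they are the data.

Let $K$ denote the transition operator of the exchange step on $L^2(P)$.

\begin{lemma}\label{lem:exchange}
The operator $K$ is self-adjoint and satisfies $0\preceq K\preceq I$. Its Dirichlet form is
\begin{equation}\label{dirichlet}
\cE(g):=\langle g,(I-K)g\rangle=\frac1{2a^2}\E\Big[W_sW_t\,\big(g(x_s)-g(x_t)\big)^2\Big],
\end{equation}
where $(x,z_1,z_2)\sim P^3$ and $s,t\sim\Unif(0,\delta)$ are independent.
\end{lemma}

\subsection{A Rotate-and-Discard Algorithm}\label{sub:alg}

The sampler maintains a list of points. A \emph{rotation step} replaces a list $X$ of length $M$ by $OX$, where $O$ is drawn from the Haar distribution on $\cO_M$. Alternating such rotations with contact to an outside source is the idea of the model of \citet{Kac} with a thermostat \citep{BLV}. In our case the source is itself truncated.

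For an integer $m\ge1$, set
\begin{equation}\label{tuning}
\delta=2^{-13}\alpha^{9}m^{-1/2},\qquad T=\big\lceil 2^{48}\alpha^{-34}m^2\big\rceil .
\end{equation}
We start from a list of $6m$ observations and perform $m$ \emph{stages}. A stage begins with a rotation step. It then repeats $T$ times an exchange step on the first point of the list, followed by a rotation step. Finally, it discards the last five points. The output is the list of $m$ points that remains after the last stage.

\begin{theorem}\label{thm:main}
For all $d$, $\mu$, $\Sigma$ and $w$ with $\int w\,dP\ge\alpha$, the law $\nu_m$ of the output satisfies
$$
\chi^2(\nu_m\,\|\,P^{m}):=\int\Big(\frac{d\nu_m}{dP^m}-1\Big)^2dP^m\;\le\;2^{-m}.
$$
The sampler uses $n_m=6m+2mT\le2^{50}\alpha^{-34}m^3$ observations, at most $n_m$ queries, and $O(n_m m^2(m+d))$ arithmetic operations.
\end{theorem}

We count operations in exact real arithmetic, with access to uniform and standard normal random numbers. Since total variation distance is at most $\frac12\sqrt{\chi^2}$, a single draw of accuracy $\varepsilon$ costs $O(\alpha^{-34}\log^3(1/\varepsilon))$ observations. Independent runs give a general reduction.

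\begin{corollary}\label{cor:reduction}
Let $N\ge1$, $\varepsilon\in(0,1/2]$ and $m=\lceil\log_2(N/\varepsilon^2)\rceil$. From $O(\alpha^{-34}(N+m)m^2)$ observations and queries one can generate, in polynomial time, $N$ points whose joint law is within total variation distance $\varepsilon$ of $P^N$. Hence, if a procedure succeeds with probability $p$ on $N$ draws from $P$, then it succeeds with probability at least $p-\varepsilon$ on these points.
\end{corollary}

The procedure in Corollary~\ref{cor:reduction} is arbitrary. It may be a test, a confidence set, a sparse principal component analysis, or a regression of one coordinate on the others. Structural assumptions on $\mu$ and $\Sigma$ remain available to it, because the sampler targets $P$ itself.

\section{Estimation from the Corrected Sample}\label{sec:est}

For specific estimators, it may be enough that each point separately has nearly the right law. In this section $Y_1,\dots,Y_N$ are the first output points of $N$ runs of the sampler on disjoint blocks of observations.

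\subsection{Means and Covariances}

Let $\hat\mu=N^{-1}\sum_iY_i$ and $\hat\Sigma=N^{-1}\sum_i(Y_i-\hat\mu)(Y_i-\hat\mu)^T$. These estimators have the same dependence on the dimension as they do without truncation.

\begin{corollary}\label{cor:moments}
Let $\varepsilon,\beta\in(0,1/2]$ and $m=\lceil2\log_2(4/\varepsilon)\rceil$, so that the $N$ runs use $O(\alpha^{-34}N\log^3(1/\varepsilon))$ observations. There is a universal constant $C$ such that each of the following holds with probability at least $1-\beta$.
\begin{enumerate}
\item[(i)] If $N\ge C(d+\log(1/\beta))/\varepsilon^2$, then
$$
|\Sigma^{-1/2}(\hat\mu-\mu)|\le\varepsilon,\qquad(1-\varepsilon)\Sigma\preceq\hat\Sigma\preceq(1+\varepsilon)\Sigma .
$$
\item[(ii)] If $N\ge C\log(d/\beta)/\varepsilon^2$, then for all $j,k$,
$$
|\hat\mu_j-\mu_j|\le\varepsilon\sqrt{\Sigma_{jj}},\qquad|\hat\Sigma_{jk}-\Sigma_{jk}|\le\varepsilon\sqrt{\Sigma_{jj}\Sigma_{kk}} .
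$$
\end{enumerate}
\end{corollary}

\subsection{Contaminated Data}

Each observation affects only one of the points $Y_i$, and the size of a block does not depend on $d$. A small fraction of outliers among the observations therefore produces a small fraction of outliers among the $Y_i$.

\begin{corollary}\label{cor:robust}
Let $\eta\in(0,1/2]$, and suppose that an adversary inspects the observations and replaces a fraction $\eta$ of them. There is an algorithm, with sample size and running time polynomial in $d$, $1/\eta$ and $1/\alpha$, that with probability at least $0.8$ returns a normal distribution within total variation distance $O(\alpha^{-34}\eta\log^{9/2}(1/\eta))$ of $P$.
\end{corollary}

\begin{remark}[Privacy]
Suppose that $w$ is public. If one observation is changed and the randomness of the sampler and the oracle is held fixed, then at most one $Y_i$ changes. A differentially private procedure applied to $Y_1,\dots,Y_N$ is thus differentially private for the truncated data, with the same privacy parameters.
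\end{remark}

\section{Theory for the Sampler}\label{sec:theory}

The set $S$ may have structure at arbitrarily fine scales, which makes it difficult to bound the spectral gap of $K$. We do not need such a bound. In Section~\ref{sub:contraction} we show that the exchange step controls smooth functions, and that discarding points produces smooth densities. In Section~\ref{sub:lower} we show that the dependence on $\alpha$ and $\varepsilon$ is of the right form.

\subsection{Contraction in one stage}\label{sub:contraction}

The map $\tau(x)=\mu+\Sigma^{1/2}x$, applied to every point of a list, commutes with each $O\in\cO_M$. A run of the sampler for $(P,w)$ is therefore the image under $\tau$ of a run for $(\gamma,w\circ\tau)$, where $\gamma=N(0,I)$. This bijection changes neither $a$ nor the $\chi^2$-divergence, so we assume that $P=\gamma$ in the analysis.

We write $\|\cdot\|$ for the $L^2$ norm under a product of copies of $\gamma$. Let $g(x,y)$ be a function of the first point $x$ of a list and of the remaining points $y$. The operator $K$ and the gradient $\nabla$ act on $x$ only, and $\cE(g)$ is given by \eqref{dirichlet} with an additional average over $y$. Let $g=\sum_{k\ge0}g_k$ be the decomposition of $g$ by Hermite degree in $x$, and define $Lg=\sum_kk\,g_k$. Then
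\begin{equation}\label{hermite}
\|\nabla g\|^2=\sum_kk\|g_k\|^2,\qquad\|\nabla^2g\|^2=\sum_kk(k-1)\|g_k\|^2\le\|Lg\|^2,
\end{equation}
where the Hessian is measured in Frobenius norm.

Our first inequality says that averaging a rotation invariant function over five points gains two derivatives, in every dimension.

\begin{lemma}\label{lem:smooth}
Let $M\ge6$, let $f\in L^2(\gamma^M)$ be invariant under $\cO_M$, and let $g=\E(f\,|\,x_1,\dots,x_{M-5})$. Then $\|Lg\|^2\le6\|f\|^2$.
\end{lemma}

A function with two derivatives is almost linear along the short arc $(x_\theta)_{0\le\theta\le\delta}$. The slope of a linear function can be read off from any sufficiently large subset of the arc, however irregular. This leads to the second inequality, in which $w$ enters the constants only through $a$.

\begin{lemma}\label{lem:interp}
For every $\delta>0$ and every square integrable $g$ with $\|Lg\|<\infty$,
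$$
\|\nabla g\|^2\le2^{18}\Big(a^{-12}\delta^2\,\|Lg\|^2+a^{-10}\delta^{-2}\,\cE(g)\Big).
$$
\end{lemma}

A small step size makes the first term small, and a long stage makes the second term small. Together with the Gaussian Poincar\'e inequality, this gives a contraction.

\begin{lemma}\label{lem:stage}
Let $6\le M\le6m$, and let $\delta$ and $T$ be as in \eqref{tuning}. If a stage starts from a list with law $\nu$ on $(\R^d)^M$ and ends with law $\nu'$, then
$$
\chi^2(\nu'\,\|\,\gamma^{M-5})\le\frac{\alpha^6}{2}\,\chi^2(\nu\,\|\,\gamma^{M}).
$$
\end{lemma}

Each of the $6m$ initial observations contributes a factor of at most $1/\alpha$ to the divergence. Thus a stage cancels the contribution of six points while using up only five, and Theorem~\ref{thm:main} follows.

\subsection{Lower bounds}\label{sub:lower}

Example~\ref{ex:window} shows that a power of $1/\alpha$ and a power of $\log(1/\varepsilon)$ are both unavoidable.

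\begin{theorem}\label{thm:lower}
Let $d=1$ and $\alpha\le1/2$. Suppose that a procedure uses $n$ observations and any number of queries, and that its output is within total variation distance $\varepsilon$ of $P^N$ whenever $a\ge\alpha$. There are universal positive constants $c_0$, $N_0$ and $\varepsilon_0$ such that
\begin{enumerate}
\item[(i)] if $N\ge N_0$ and $\varepsilon\le0.1$, then $n\ge c_0N/\alpha^4$;
\item[(ii)] if $N\ge1$ and $\varepsilon\le\varepsilon_0$, then $n\ge c_0\log(1/\varepsilon)$.
\end{enumerate}
\end{theorem}

\section{Conclusion}\label{sec:concl}

We have shown that a truncated normal sample can be converted into a nearly untruncated one at a cost that does not depend on the dimension. The conversion needs only a membership oracle and a lower bound on the probability of being observed. When that probability is bounded away from zero, truncation raises the sample size needed for any inference problem about a normal population by at most a polylogarithmic factor, and polynomial-time procedures remain polynomial-time.

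The result is theoretical. We have not optimized the constants in \eqref{tuning}, and they are far too large for practical use. Two quantitative questions remain open. The best exponent of $1/\alpha$ lies between $4$ and $34$, and we do not know whether the factor $\log^2N$ in Corollary~\ref{cor:reduction} can be replaced by a constant.

\appendix

\section{Proof of theorems}\label{app:proofs}

Besides \eqref{hermite}, we use the following facts about the standard normal distribution, which hold in every dimension; see \citet{BGL}. In (G1) and (G4), $\zeta\sim\gamma$ is independent of $x$ and $r\in[-1,1]$.
\begin{enumerate}
\item[(G1)] Orthogonal changes of variables preserve Hermite degree. If $h$ has pure Hermite degree $k$, then $\E[h(rx+\sqrt{1-r^2}\,\zeta)\,|\,x]=r^kh(x)$ (Mehler's formula).
\item[(G2)] The variance of a function is at most the expected squared norm of its full gradient (Poincar\'e inequality).
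\item[(G3)] If $p$ is a probability density with respect to $\gamma$, then $\KL(p\gamma\,\|\,\gamma)\le\frac12\int_{\{p>0\}}|\nabla p|^2/p\;d\gamma$ \citep{Gross}.
\item[(G4)] If $x\sim p\gamma$, then the law of $rx+\sqrt{1-r^2}\,\zeta$ has Kullback--Leibler divergence at most $r^2\KL(p\gamma\,\|\,\gamma)$ from $\gamma$.
\end{enumerate}

\subsection{Proof of Lemma \ref{lem:exchange}}

The two observations have density $W_0/a^2$ with respect to $P^2$, and the move is accepted with probability $W_{s-t}$. For $g,h\in L^2(P)$ we therefore have
$$
\langle h,(I-K)g\rangle=a^{-2}\E\big[W_0W_{s-t}\,h(x_0)\big(g(x_0)-g(x_{s-t})\big)\big].
$$
By Lemma~\ref{lem:inv}, the process $\theta\mapsto O_\theta(x,z_1,z_2)$ is stationary under $P^3$. Shifting both angles by $t$ gives
\begin{equation}\label{bilinear}
\langle h,(I-K)g\rangle=a^{-2}\E\big[W_sW_t\,h(x_t)\big(g(x_t)-g(x_s)\big)\big].
\end{equation}
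We average \eqref{bilinear} with the same expression in which $s$ and $t$ are interchanged, and obtain
$$
\langle h,(I-K)g\rangle=\frac1{2a^2}\E\big[W_sW_t\big(h(x_s)-h(x_t)\big)\big(g(x_s)-g(x_t)\big)\big].
$$
This proves self-adjointness, formula \eqref{dirichlet} and $K\preceq I$. Finally, \eqref{bilinear} with $h=g$ yields
$$
a^2\cE(g)=\E\big[W_sW_t\,g(x_t)^2\big]-\E\Big[\Big(\frac1\delta\int_0^\delta W_\theta\,g(x_\theta)\,d\theta\Big)^2\Big]
\le\E\big[W_t\,g(x_t)^2\big]=a^2\|g\|^2,
$$
so $K\succeq0$. \qed

\subsection{Proof of Lemma \ref{lem:smooth}}

Consider the block of six points $x_1,x_{M-4},\dots,x_M$. Let $R_6$ be the operator that averages a function over the action of $\cO_6$ on this block. It is an orthogonal projection, and $R_6f=f$. Write $f=\sum_kf_k$, where $f_k$ has total Hermite degree $k$ in the block. By (G1), $R_6$ preserves this degree, so $R_6f_k=f_k$.

Averaging over the last five points keeps exactly the Hermite terms that have degree zero in those points. Hence the component of $g$ of degree $k$ in $x_1$ is $g_k=\E(f_k\,|\,x_1,\dots,x_{M-5})$, and
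$$
\|g_k\|^2=\langle f_k,g_k\rangle=\langle f_k,R_6g_k\rangle\le\|f_k\|\,\|R_6g_k\| .
$$
The function $g_k$ depends on the block only through $x_1$. A matrix $O\in\cO_6$ replaces $x_1$ by $O_{11}x_1+(1-O_{11}^2)^{1/2}\zeta$, where $\zeta\sim\gamma$ is independent of $x_1,\dots,x_{M-5}$. Mehler's formula gives $\|R_6g_k\|^2=\langle g_k,R_6g_k\rangle=\E(O_{11}^k)\|g_k\|^2$ for a Haar distributed $O$. Consequently,
\begin{equation}\label{degreebound}
\|g_k\|^2\le\E(O_{11}^k)\,\|f_k\|^2 .
\end{equation}

It remains to bound $\E(O_{11}^k)$. The vector $e_1-\one/6$ has squared length $5/6$ and lies in the five-dimensional space $\one^\perp$, on which $O$ acts as a Haar orthogonal matrix. Thus $O_{11}=1/6+5V/6$, where $V$ is a coordinate of a uniform point on the unit sphere of $\R^5$. The density of $V$ is $\frac34(1-v^2)\le\frac32(1-v)$ on $[-1,1]$. It follows that $O_{11}\ge-2/3$, and that its density at $r$ is at most $\frac32(\frac65)^2(1-r)=2.16\,(1-r)$. Treating positive and negative values separately, we get
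$$
k^2\E(O_{11}^k)\le\frac{2.16\,k^2}{(k+1)(k+2)}+k^2\Big(\frac23\Big)^k\le2.16+3.3<6 .
$$
Multiplying \eqref{degreebound} by $k^2$ and summing over $k$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:interp}}

We may assume that $g$ is a polynomial. Indeed, by \eqref{hermite} and $0\preceq I-K\preceq I$, all three terms of the inequality converge along the partial sums of the Hermite expansion of $g$ in $(x,y)$. Let $D=\|\nabla g\|^2$. We may also assume that
\begin{equation}\label{largeD}
D>11\,a^{-2}\delta^2\|Lg\|^2,
\end{equation}
since otherwise there is nothing to prove. Under $\E$, the variables $x,y,z_1,z_2$ are independent and standard normal, and $s,t\sim\Unif(0,\delta)$ are independent of them and of each other.

\medskip\noindent\emph{Step 1: linearization along the arc.}
Let $G(\theta)=g(x_\theta,y)$. This is a stationary process, and by (G1) we have $\E[G(\theta)G(0)]=\sum_k\|g_k\|^2\rho(\theta)^k$. The second moment of $G''(\theta)$ is the fourth derivative of this function at zero. Now $\rho^k$ is the characteristic function of a sum of $k$ independent uniform variables on $\{-1,0,1\}$. The fourth moment of that sum is $\frac23k+\frac43k(k-1)\le\frac43k^2$. Therefore
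$$
\E\big[G''(\theta)^2\big]\le\tfrac43\|Lg\|^2\qquad\text{for all }\theta .
$$
The remainder $G(s)-G(t)-(s-t)G'(0)$ is at most $\delta\int_0^\delta|G''(\theta)|\,d\theta$ in absolute value, so its second moment is at most $\frac43\delta^4\|Lg\|^2$. Using $0\le W_sW_t\le1$ and \eqref{dirichlet}, we obtain
\begin{equation}\label{linearized}
\E\big[W_sW_t\,(s-t)^2\,G'(0)^2\big]\le4a^2\cE(g)+\tfrac83\delta^4\|Lg\|^2 .
\end{equation}

\medskip\noindent\emph{Step 2: averaging over the angles.}
Let $A=\delta^{-1}\int_0^\delta W_\theta\,d\theta\in[0,1]$. If $A>0$, then $W_\theta/(A\delta)$ is a probability density on $[0,\delta]$ that is bounded by $1/(A\delta)$. Its variance is at least $(A\delta)^2/12$, the variance of a uniform density of that height. Hence, for any value of $A$,
\begin{equation}\label{spread}
\frac1{\delta^2}\int_0^\delta\!\!\int_0^\delta W_sW_t\,(s-t)^2\,ds\,dt\ge2A^2\,\frac{(A\delta)^2}{12}=\frac{\delta^2A^4}6 .
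\end{equation}
Let $\pi$ be the law of $(x,y,z_1,z_2)$ that has density $|\nabla g(x,y)|^2/D$ with respect to the standard normal law. Under $\pi$, the pair $(z_1,z_2)$ is still standard normal and independent of $(x,y)$. In particular,
$$
\xi=\frac{\langle\nabla g(x,y),\,z_1-z_2\rangle}{\sqrt2\,|\nabla g(x,y)|}
$$
is $N(0,1)$ under $\pi$. The velocity of $x_\theta$ at zero is $(z_1-z_2)/\sqrt3$, so $G'(0)^2=\frac23|\nabla g|^2\xi^2$. Combining \eqref{linearized} and \eqref{spread} gives
\begin{equation}\label{weighted}
D\,\E_\pi\big(\xi^2A^4\big)\le36\,a^2\delta^{-2}\cE(g)+24\,\delta^2\|Lg\|^2 .
\end{equation}

\medskip\noindent\emph{Step 3: the acceptance weight under $\pi$.}
We must rule out that the gradient is concentrated where $A$ is small. Under $\pi$, the point $x$ has density $p(x)=D^{-1}\E(|\nabla g|^2\,|\,x)$ with respect to $\gamma$. By the Cauchy--Schwarz inequality, $|\nabla p|^2\le4pD^{-1}\E(|\nabla^2g|_F^2\,|\,x)$. Hence (G3) and \eqref{hermite} give
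$$
\KL(p\gamma\,\|\,\gamma)\le2\|Lg\|^2/D .
$$

Fix $\theta\in[0,\delta]$, and let $\pi_\theta$ be the law of $(z_{1,\theta},z_{2,\theta})$ under $\pi$. Write the last two rows of $O_\theta$ as $(b\;\;B)$ with $b\in\R^2$ and $B\in\R^{2\times2}$. Then $bb^T+BB^T=I$ and
$$
|b|^2=1-\rho(\theta)^2\le2\big(1-\rho(\theta)\big)\le\tfrac23\delta^2 .
$$
Apply to the pair $(z_{1,\theta},z_{2,\theta})$ an orthogonal $2\times2$ matrix that sends $b$ to $(|b|,0)^T$. This transformation preserves $\gamma^2$. Under $\pi$, it produces a pair distributed as $(|b|x+\sqrt{1-|b|^2}\,\zeta_1,\;\zeta_2)$, where $\zeta_1,\zeta_2\sim\gamma$ and $x\sim p\gamma$ are independent. By (G4) and \eqref{largeD},
$$
\KL(\pi_\theta\,\|\,\gamma^2)\le|b|^2\KL(p\gamma\,\|\,\gamma)\le\frac{4\delta^2\|Lg\|^2}{3D}\le\frac{a^2}8 .
$$
We have $\E(W_\theta)=a^2$ and, by convexity, $e^{-W_\theta}\le1-(1-e^{-1})W_\theta$. The Gibbs variational inequality now yields
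$$
\E_\pi(W_\theta)\ge-\log\E\big(e^{-W_\theta}\big)-\KL(\pi_\theta\,\|\,\gamma^2)\ge\Big(1-\frac1e-\frac18\Big)a^2\ge\frac{a^2}2 .
$$
Averaging over $\theta$ shows that $\E_\pi(A)\ge a^2/2$.

\medskip\noindent\emph{Step 4: conclusion.}
Let $F=\{|\xi|\ge a^2/4\}$. The standard normal density is less than $1/2$, so $\pi(F^c)\le a^2/4$. Since $A\le1$, it follows that $\E_\pi(AI_F)\ge a^2/4$. By Jensen's inequality,
$$
\E_\pi\big(\xi^2A^4\big)\ge(a^2/4)^2\,\E_\pi\big[(AI_F)^4\big]\ge(a^2/4)^6=2^{-12}a^{12}.
$$
Substituting this in \eqref{weighted} proves the lemma, because $36\cdot2^{12}\le2^{18}$. \qed

\subsection{Proof of Lemma \ref{lem:stage}}

We may assume that $\nu$ has density $1+f$ with respect to $\gamma^M$, where $f$ has mean zero and $\|f\|^2=\chi^2(\nu\,\|\,\gamma^M)<\infty$. The transition operator $R$ of a rotation step is the orthogonal projection on the functions that are invariant under $\cO_M$. By Lemma~\ref{lem:exchange}, $Q=RKR$ is self-adjoint, $0\preceq Q\preceq I$ and $Q1=1$. Since $R(KR)^T=Q^T$, the list has density $1+\tilde f$ just before points are discarded, where $\tilde f=Q^Tf$ and the superscript denotes the $T$th power.

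We have $R\tilde f=\tilde f$ and $\|\tilde f\|\le\|f\|$. The spectral theorem gives
$$
\cE(\tilde f)=\langle\tilde f,(I-Q)\tilde f\rangle\le\max_{0\le\lambda\le1}\lambda^{2T}(1-\lambda)\,\|f\|^2\le\frac{\|f\|^2}{2T}.
$$
The law $\nu'$ has density $1+g$, where $g=\E(\tilde f\,|\,x_1,\dots,x_{M-5})$. Jensen's inequality applied in \eqref{dirichlet} shows that $\cE(g)\le\cE(\tilde f)$, and Lemma~\ref{lem:smooth} shows that $\|Lg\|^2\le6\|f\|^2$.

The group $\cO_M$ contains all permutation matrices, so $g$ is symmetric in its $M-5$ arguments. It also has mean zero, and (G2) gives $\|g\|^2\le(M-5)\|\nabla g\|^2$. By Lemma~\ref{lem:interp}, $a\ge\alpha$ and \eqref{tuning},
$$
\|g\|^2\le6m\cdot2^{18}\Big(6\alpha^{-12}\delta^2+\frac{\alpha^{-10}}{2T\delta^{2}}\Big)\|f\|^2
\le\Big(\frac{36}{256}+\frac3{16}\Big)\alpha^6\|f\|^2\le\frac{\alpha^6}2\|f\|^2 .
$$
Since $\|g\|^2=\chi^2(\nu'\,\|\,\gamma^{M-5})$, this is the claim. \qed

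\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:reduction}}

As explained in Section~\ref{sub:contraction}, we may take $P=\gamma$. Because $w^2\le w$, the initial list has divergence
$$
\chi^2\big(P_w^{6m}\,\|\,P^{6m}\big)=\Big(a^{-2}\int w^2\,dP\Big)^{6m}-1\le\alpha^{-6m}.
$$
The stages start from lists of lengths $6m,6m-5,\dots,m+5$, all of which are at least six. Applying Lemma~\ref{lem:stage} $m$ times gives $\chi^2(\nu_m\,\|\,P^m)\le(\alpha^6/2)^m\alpha^{-6m}=2^{-m}$.

There are $mT$ exchange steps, and each uses two observations and two queries. A Haar element of $\cO_M$ is obtained by orthonormalizing $M-1$ standard normal vectors in $\one^\perp$. Generating and applying it takes $O(M^3+M^2d)$ operations. This proves the theorem.

For the corollary, perform $\lceil N/m\rceil\le N$ independent runs and keep $N$ of the output points. The Kullback--Leibler divergence is additive over runs and is bounded by the $\chi^2$-divergence. The joint law therefore has Kullback--Leibler divergence at most $N2^{-m}\le\varepsilon^2$ from $P^N$, and Pinsker's inequality bounds the total variation distance by $\varepsilon$. The number of observations is $\lceil N/m\rceil n_m=O(\alpha^{-34}(N+m)m^2)$. \qed

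\subsection{Proof of Corollary \ref{cor:moments}}

The vectors $u_i=\Sigma^{-1/2}(Y_i-\mu)$ are independent copies of a vector $u$ that has density $1+h$ with respect to $\gamma$, where $\|h\|\le\varepsilon/4$. Bessel's inequality for the Hermite polynomials of degrees one and two gives
$$
|\E u|^2+\tfrac12\,|\E(uu^T)-I|_F^2\le\|h\|^2 .
$$
Thus $|\E u|\le\varepsilon/4$, and $\E(uu^T)$ is within $3\varepsilon/8$ of $I$ in spectral norm.

For a unit vector $v$, the Cauchy--Schwarz inequality gives $\E\exp(\langle v,u\rangle^2/8)\le2^{1/4}\|1+h\|\le2$. So $\langle v,u\rangle$ is sub-Gaussian with a universal constant. Fix unit vectors $v,v'$. By Bernstein's inequality \citep[Section 2.8]{Vershynin}, the sample mean of $\langle v,u_i\rangle$, or of $\langle v,u_i\rangle\langle v',u_i\rangle$, differs from its expectation by more than $\varepsilon/8$ with probability at most $2\exp(-cN\varepsilon^2)$, where $c>0$ is universal.

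For (i), take a union bound over $v=v'$ in a $1/4$-net of the unit sphere with at most $9^d$ elements. With probability at least $1-\beta$, the averages $\bar u$ and $N^{-1}\sum_iu_iu_i^T$ are within $\varepsilon/4$ of their expectations in Euclidean and spectral norm, respectively. Then $|\bar u|\le\varepsilon/2$, and $\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}=N^{-1}\sum_iu_iu_i^T-\bar u\bar u^T$ is within $3\varepsilon/8+\varepsilon/4+\varepsilon^2/4\le\varepsilon$ of $I$. For (ii), take the union bound over all pairs of the $d$ unit vectors $\Sigma^{1/2}e_j/\sqrt{\Sigma_{jj}}$, and repeat the calculation entry by entry. \qed

\subsection{Proof of Corollary \ref{cor:robust}}

We use the following result of \citet{DKKLMS}. Let $\eta'$ be smaller than a universal constant, and let $N$ be a sufficiently large polynomial in $d$ and $1/\eta'$. Suppose that an adversary inspects $N$ draws from an arbitrary normal distribution and replaces at most $\eta'N$ of them. Then a polynomial-time algorithm returns, with probability at least $0.9$, a normal distribution within total variation distance $O(\eta'\log^{3/2}(1/\eta'))$ of the true one.

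Take $m=\lceil2\log_2(1/\eta)\rceil$ and $Nn_m$ observations. Without contamination, the $Y_i$ are independent and each is within total variation distance $\eta/2$ of $P$. We can couple them with independent draws from $P$ so that disagreements occur independently, each with probability at most $\eta/2$. By Chernoff's bound there are at most $\eta N$ disagreements, except with probability $e^{-\eta N/6}\le0.1$. Contamination affects at most $\eta Nn_m$ runs. We may therefore apply the quoted result with
$$
\eta'=\eta(n_m+1)=O\big(\alpha^{-34}\eta\log^3(1/\eta)\big).
$$
Since $\eta'\ge\eta$, this gives the claimed error. If $\eta'$ exceeds the universal constant, the claim is trivial because total variation distance is at most one. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

In both parts we compare two populations under the same truncation set, so the oracle does not help to tell them apart.

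For (i), let $S=[-c,c]$ have probability $\alpha$ under $N(0,1)$. Since $\alpha\le1/2$, we have $c\le2\alpha$. Compare $N(0,1)$ with $N(0,1/(1+t))$, where $t=C/\sqrt N\le1$. Both give $S$ probability at least $\alpha$. If $C$ is a large enough constant, Chebyshev's inequality for the mean of squares shows that their $N$-fold products are at total variation distance at least $0.9$. The laws of the $n$ observations must then be at distance at least $0.7$. The truncated laws belong to an exponential family whose sufficient statistic $y^2/2$ has variance at most $c^4/16\le\alpha^4$, and their natural parameters differ by $t$. Their Kullback--Leibler divergence is thus at most $t^2\alpha^4/2$. Pinsker's inequality gives $nt^2\alpha^4/2\ge2(0.7)^2$, which is the claim.

For (ii), let $S=[-1,1]$ and compare $N(0,1)$ with $N(0,1/4)$. The first truncated density is at most $e^{3/2}$ times the second. Any event concerning the output is therefore at most $e^{3n/2}$ times as likely under the first population as under the second. The set $\{y:y^2>\frac12\log(1/\varepsilon)\}$ has probability at most $\varepsilon$ under $N(0,1/4)$. Under $N(0,1)$ its probability is $\varepsilon^{1/4+o(1)}$, which exceeds $2\sqrt\varepsilon$ for small $\varepsilon$. Applying this to the first output point gives $2\sqrt\varepsilon-\varepsilon\le2\varepsilon\,e^{3n/2}$, and the claim follows. \qed

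\section{Description of the algorithm}\label{app:alg}

\begin{algorithm}[H]
\SetKwInOut{Input}{input}
\SetKwInOut{Output}{output}
\Input{$m\in\mathbb N$, $\alpha\in(0,1]$, observations from $P_w$, an oracle for $w$.}
\Output{$m$ points in $\R^d$.}
\BlankLine
Set $\delta$ and $T$ as in \eqref{tuning}\;
Set $M\leftarrow6m$, and let $X=(x_1,\dots,x_M)$ be fresh observations\;
\For{$i\in1:m$}{
  Draw a Haar matrix $O\in\cO_M$ and set $X\leftarrow OX$\;
  \For{$j\in1:T$}{
    Take fresh observations $z_1,z_2$ and draw $s,t\sim\Unif(0,\delta)$\;
    Set $(x',z_1',z_2')\leftarrow O_{s-t}(x_1,z_1,z_2)$\;
    \If{the oracle accepts both $z_1'$ and $z_2'$}{Set $x_1\leftarrow x'$\;}
    Draw a Haar matrix $O\in\cO_M$ and set $X\leftarrow OX$\;
  }
  Set $M\leftarrow M-5$ and $X\leftarrow(x_1,\dots,x_M)$\;
}
\Return{$X$}\;
\caption{Rotate-and-discard sampler for the untruncated distribution.}
\end{algorithm}

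\begin{thebibliography}{99}

\bibitem[Bakry et~al.(2014)]{BGL}
Bakry, D., Gentil, I., and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.

\bibitem[Bhattacharyya et~al.(2021)]{BDNP}
Bhattacharyya, A., Desai, R., Nagarajan, S.~G., and Panageas, I. (2021). Efficient statistics for sparse graphical models from truncated samples. In \emph{AISTATS}. arXiv:2006.09735.

\bibitem[Bonetto et~al.(2014)]{BLV}
Bonetto, F., Loss, M., and Vaidyanathan, R. (2014). The Kac model coupled to a thermostat. \emph{Journal of Statistical Physics}, 156.

\bibitem[Canonne et~al.(2018)]{CGR}
Canonne, C.~L., Gouleakis, T., and Rubinfeld, R. (2018). Sampling correctors. \emph{SIAM Journal on Computing}, 47. arXiv:1504.06544.

\bibitem[Canonne et~al.(2025)]{CGWY}
Canonne, C.~L., Gouleakis, T., Wang, Y., and Yang, J.~Q. (2025). Gaussian mean testing under truncation. arXiv:2504.04682.

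\bibitem[Daskalakis et~al.(2018)]{DGTZ}
Daskalakis, C., Gouleakis, T., Tzamos, C., and Zampetakis, M. (2018). Efficient statistics, in high dimensions, from truncated samples. In \emph{FOCS}, pages 639--649. arXiv:1809.03986.

\bibitem[Diakonikolas et~al.(2019)]{DKKLMS}
Diakonikolas, I., Kamath, G., Kane, D., Li, J., Moitra, A., and Stewart, A. (2019). Robust estimators in high-dimensions without the computational intractability. \emph{SIAM Journal on Computing}, 48.

\bibitem[Fotakis et~al.(2020)]{FKT}
Fotakis, D., Kalavasis, A., and Tzamos, C. (2020). Efficient parameter estimation of truncated Boolean product distributions. In \emph{COLT}. arXiv:2007.02392.

\bibitem[Galton(1897)]{Galton}
Galton, F. (1897). An examination into the registered speeds of American trotting horses, with remarks on their value as hereditary data. \emph{Proceedings of the Royal Society of London}, 62.

\bibitem[Gross(1975)]{Gross}
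Gross, L. (1975). Logarithmic Sobolev inequalities. \emph{American Journal of Mathematics}, 97.

\bibitem[Kac(1956)]{Kac}
Kac, M. (1956). Foundations of kinetic theory. In \emph{Proceedings of the Third Berkeley Symposium on Mathematical Statistics and Probability}, volume~3.

\bibitem[Karatapanis et~al.(2025)]{KKT}
Karatapanis, K., Kontonis, V., and Tzamos, C. (2025). Oracle efficient truncated statistics. In \emph{ICLR}.

\bibitem[Kontonis et~al.(2019)]{KTZ}
Kontonis, V., Tzamos, C., and Zampetakis, M. (2019). Efficient truncated statistics with unknown truncation. In \emph{FOCS}. arXiv:1908.01034.

\bibitem[Langsrud(2005)]{Langsrud}
Langsrud, {\O}. (2005). Rotation tests. \emph{Statistics and Computing}, 15.

\bibitem[Lee et~al.(2024)]{LMZ}
Lee, J.~H., Mehrotra, A., and Zampetakis, M. (2024). Efficient statistics with unknown truncation, polynomial time algorithms, beyond Gaussians. In \emph{FOCS}. arXiv:2410.01656.

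\bibitem[Liu et~al.(2026)]{LSSW}
Liu, H., Sridharan, D.~N., Steurer, D., and Wiedmer, M. (2026). Fast algorithms for learning a Gaussian under halfspace truncation with optimal sample complexity. arXiv:2606.27298.

\bibitem[M{\o}ller et~al.(2006)]{Moller}
M{\o}ller, J., Pettitt, A.~N., Reeves, R., and Berthelsen, K.~K. (2006). An efficient Markov chain Monte Carlo method for distributions with intractable normalising constants. \emph{Biometrika}, 93.

\bibitem[Murray et~al.(2010)]{MAM}
Murray, I., Adams, R.~P., and MacKay, D.~J.~C. (2010). Elliptical slice sampling. In \emph{AISTATS}.

\bibitem[Murray et~al.(2006)]{MGM}
Murray, I., Ghahramani, Z., and MacKay, D.~J.~C. (2006). MCMC for doubly-intractable distributions. In \emph{UAI}.

\bibitem[Vershynin(2018)]{Vershynin}
Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

\end{thebibliography}

\end{document}
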